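\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Tri}{\mathcal{T}}
\newcommand{\Qu}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Packing, covering and quantization on the sphere]{The order of the second term in the packing, covering and quantization problems on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order of the first correction to the hexagonal asymptotics is determined for optimal arrangements of $N$ points on the two-dimensional sphere. The relative error is of exact order $N^{-1/3}$ in the Tammes packing problem, and of exact order $N^{-1/2}$ in the covering and quantization problems. Optimal quantizers, as well as the convex polyhedra with $N$ faces that solve the isoperimetric problem, have a number of non-hexagonal cells of exact order $N^{1/2}$. In particular, Goldberg's conjecture on medial polyhedra fails for all large $N$. In each problem the error is regrouped into energies of triangular cells, and curvature is treated as a lattice mismatch. The lower bounds follow from two discrete rigidity estimates which need no reference configuration. The upper bounds of order $N^{-1/2}$ are attained by a hierarchy of grain boundaries.
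\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how far the best arrangements of $N$ points on the unit sphere $S_1\subset\R^3$ stay from the hexagonal optimum of the plane. For sets $X\subset S_1$ of $N$ points we consider
\[
d_N:=\max_X\min_{\substack{x,x'\in X\\x\ne x'}}|x-x'|,\qquad
\rho_N:=\min_X\max_{S_1}\dist(\cdot,X),\qquad
q_N:=\min_X\int_{S_1}\dist^2(\cdot,X).
\]
These are the Tammes (or packing) problem, the covering problem and the quantization problem. Their leading terms are those of the triangular lattice \cite{FT,HW,Gr1}, namely
\begin{equation}\label{errors}
\begin{gathered}
d_N=\Big(\frac{8\pi}{\sqrt3\,N}\Big)^{1/2}(1-\delta^{\rm p}_N),\qquad
\rho_N=\Big(\frac{8\pi}{3\sqrt3\,N}\Big)^{1/2}(1+\delta^{\rm c}_N),\\
q_N=\frac{40\pi^2}{9\sqrt3\,N}\,(1+\delta^{\rm q}_N),
\end{gathered}
\end{equation}
where the three relative errors tend to zero. They measure the cost of wrapping a crystal around a curved surface.

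The question of their size goes back to the middle of the last century. The inequalities of L.~Fejes T\'oth \cite{FT}, and Robinson's refinement for packings \cite{Ro}, detect a correction of order $1/N$. As far as we know, later lower bounds exceed $1/N$ only by slowly growing factors; see \cite{BF,Bo2}. In the other direction, Habicht and van der Waerden \cite{HW} proved $\delta^{\rm p}_N=O(N^{-1/6})$. A patchwork of nearly flat lattices gives $O(N^{-1/3})$, an exponent which goes back to van der Waerden \cite{vdW}. Error estimates for the related problem of approximation by polytopes are given in \cite{Bo1}. To the best of our knowledge, the order of none of the errors in \eqref{errors} was known.

A companion question concerns the structure of the optimizers. Most Voronoi cells are nearly regular hexagons \cite{Gr1}, and Euler's formula forces only a bounded number of exceptions, for instance twelve pentagons. Goldberg \cite{Go} conjectured that the convex polyhedron with $N$ faces and least isoperimetric quotient is \emph{medial}, which for large $N$ means that it has twelve pentagons and $N-12$ hexagons. Numerical searches suggested exceptions for particular values of $N$ \cite{Scho}. Continuum theory and experiments on spherical crystals predict instead chains of defects, called scars, with a total number of defects of order $\sqrt N$ \cite{BNT,Ba}.

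Our main result, Theorem \ref{main}, answers both questions. We prove that
\[
\delta^{\rm p}_N\asymp N^{-1/3},\qquad \delta^{\rm c}_N\asymp N^{-1/2},\qquad \delta^{\rm q}_N\asymp N^{-1/2}.
\]
Thus the patchwork has the optimal order for packing, but not for covering. We also prove that optimal quantizers and isoperimetric polyhedra have a number of non-hexagonal cells of order $\sqrt N$, and that every cap of fixed size contains a fixed fraction of them. We do not prove that the rescaled errors converge.

Our starting point is the method used by Kreutz and Piovano \cite{KP} for strained crystalline films, which builds on \cite{Schm}. They regroup a bond energy into triangular cells and show that each cell controls the distance of a deformation gradient from the rotations, up to the lattice mismatch. They then apply the rigidity estimate of \cite{FJM} on subdomains. We dilate the sphere to a radius $R\asymp\sqrt N$, so that neighboring points are at distance about one, and we take the Delaunay triangles as cells. Writing $\eps(T)$ for the largest deviation from $1$ of a side of the triangle $T$, we meet two energies:
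\begin{itemize}
\item[a)] $E_2=\sum_T\eps(T)^2$, which is controlled in the covering and quantization problems;
\item[b)] $E_1=\sum_T\eps(T)$, which is controlled in the packing problem.
\end{itemize}
In stereographic coordinates the conformal factor acts as a slowly varying mismatch. The main difference from \cite{KP} is that there is no reference lattice, so that dislocations and grain boundaries are free to relax this mismatch.

In case a) we prove that $nE_2\geq cR^2$, where $n$ is the number of defects. Lattice coordinates exist on discs without defects, and the sixth power of their complex derivative does not depend on the choice of coordinates. It is a version of the bond-orientational order parameter of \cite{NH}. Local rigidity shows that this function is almost holomorphic, while curvature gives it a modulus that no holomorphic function has.

In case b) we prove that $E_1\geq cR^{4/3}$. Since \cite{FJM} has no $L^1$ version, we represent the configuration by a density wave, as is done in phase-field crystal models \cite{EG}. This wave solves the Helmholtz equation up to an error bounded by the cell energies, whatever the local orientation. Hence its local Fourier coefficients are transported along straight lines. Comparing their phases on the sides and diagonals of a hexagon of size $R^{2/3}$ reveals the curvature.

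For the upper bound in case a) we orient grains of size $R^{2/3}$ by parallel transport along a dyadic tree, in the spirit of Alberti's construction of functions with prescribed gradient \cite{Al}. Most grain boundaries then have very small angles. We resolve them into dislocations, following the mechanism of Read and Shockley \cite{RS}; rigorous planar constructions are in \cite{LL,FGS,ST}. The covering constraint further requires an interpolation that preserves area to second order.

The paper is organized as follows. Section \ref{setting} contains the notation and the discrete model. In Section \ref{rigidity} we prove the two rigidity estimates. In Section \ref{asymptotic} we state the main theorem and prove the lower bounds, the upper bounds and the estimate on the defects.

\section{The mathematical setting}\label{setting}

We denote by $S_R\subset\R^3$ the sphere of radius $R$. Distances are Euclidean unless they are called geodesic, so that a cap of radius $s$ has area $\pi s^2$. Planar discs are denoted by $B_s(y)$, or by $B_s$ if $y=0$. We identify $\R^2$ with $\mathbb C$. The triangular lattice $\Lat:=\mathbb Z+e^{i\pi/3}\mathbb Z$ has area $\sqrt3/2$ per point and covering radius $1/\sqrt3$. We set
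\[
N_R:=\frac{8\pi}{\sqrt3}R^2,\qquad r:=R^{2/3},
\]
and we define $R_N$ by $N_{R_N}=N$.

The constants $c,C>0$ do not depend on $R$ or on the configuration, but may depend on the parameters $M,\kappa,\alpha$ below. We write $a\asymp b$ if $cb\le a\le Cb$. Throughout, $R$ and $N$ are sufficiently large in terms of these parameters.

\subsection{The extremal problems}

A finite set $X\subset S_R$ is \emph{$\kappa$-separated} if its points have mutual distance at least $\kappa$. It is \emph{$M$-dense} if $\dist(\cdot,X)\le M$ on $S_R$.

\medskip
\textbf{Packing and covering.} Let $N^{\rm p}(R)$ be the largest cardinality of a $1$-separated subset of $S_R$, and $N^{\rm c}(R)$ the least cardinality of a $1/\sqrt3$-dense one. By scaling,
\begin{equation}\label{dictionary}
d_N\ge\frac1R\iff N^{\rm p}(R)\ge N,\qquad\quad \rho_N\le\frac1{\sqrt3R}\iff N^{\rm c}(R)\le N .
\end{equation}

\textbf{Quantization.} For $X\subset S_R$ we set $\Qu(X):=\int_{S_R}\dist^2(\cdot,X)$. Its minimum over sets of $N$ points is $R^4q_N$.

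\medskip
\textbf{Polyhedra.} Let $I_N$ be the least value of $\mathrm{area}^3/\mathrm{volume}^2$ among convex polyhedra with at most $N$ faces. By the theorem of Lindel\"of and Minkowski (see \cite{FT}), minimizers exist and each of them is circumscribed about a sphere.

If a polyhedron is circumscribed about $S_1$ and touches it at the set $X$, its faces project radially onto the Voronoi cells of $X$. Its area is $\int_{S_1}(1-\frac12\dist^2(\cdot,X))^{-3}$, which is three times its volume. Therefore
\begin{equation}\label{poly}
I_N=36\pi+\frac{27}{2R^4}\min_{X\subset S_R,\ \#X=N}\Qu^*(X),\qquad
\Qu^*(X):=\int_{S_R}f_R(\dist(\cdot,X)),
\end{equation}
where $f_R(t):=\frac23R^2\big((1-\frac{t^2}{2R^2})^{-3}-1\big)$ for $t<\sqrt2R$, and $f_R:=+\infty$ otherwise. Note that $\Qu^*(X)=\Qu(X)+O(1)$ if $X$ is $M$-dense.

\subsection{The discrete model}

Let $X\subset S_R$ be $M$-dense.

\medskip
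\textbf{The triangulation.} We subdivide the faces of the convex hull of $X$ by diagonals. This gives a Delaunay triangulation $\Tri$ with $2\#X-4$ flat triangles and $3\#X-6$ edges. The plane of a triangle cuts off a cap of radius at most $M$ with no point of $X$ in its interior. Hence all circumradii are at most $M$, the hull contains the ball of radius $R-M^2/(2R)$, and
\begin{equation}\label{hull}
4\pi R^2-C\le\sum_{T\in\Tri}|T|\le4\pi R^2 .
\end{equation}

\textbf{The cell energies.} For a triangle $T$ with sides $l_1,l_2,l_3$, and for $p=1,2$, we set
\[
\eps(T):=\max_i|l_i-1|,\qquad E_p(X):=\sum_{T\in\Tri}\eps(T)^p .
\]

\textbf{Defects.} Fix $\kappa\in(0,\frac12]$, and call a triangle \emph{thin} if it has a side shorter than $\kappa$. Let $D(X)$ be the set of vertices which have degree different from six or belong to a thin triangle. If $\eps(T)$ is small enough for all triangles at a vertex, then this vertex is not in $D(X)$ and its Voronoi cell is a hexagon. Consequently
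\begin{equation}\label{fewdefects}
\#D(X)+\#\{\text{non-hexagonal Voronoi cells}\}\le CE_2(X).
\end{equation}

\textbf{Stereographic coordinates.} Given $x_0\in S_R$, we project from $-x_0$ onto the tangent plane at $x_0$. If $x,x'\in S_R$ have images $z,z'$, then
\begin{equation}\label{stereo}
|x-x'|=\frac{|z-z'|}{\sqrt{\lambda(z)\lambda(z')}},\qquad \lambda(z):=1+\frac{|z|^2}{4R^2},
\end{equation}
and the Laplace--Beltrami operator becomes $\lambda^2\Delta$. Caps avoiding $-x_0$ are mapped to discs. The corresponding triangles of $\Tri$ are therefore mapped to a planar Delaunay triangulation, which covers $B_R$ by triangles of bounded diameter. We keep the notation $\eps(T)$ for the value of the original triangle, and we regard $\eps$ as a piecewise constant function on $B_R$.

\section{Rigidity}\label{rigidity}

In this section we bound the energies $E_2$ and $E_1$ from below. We use the following case of the geometric rigidity estimate.

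\begin{theorem}[{\cite[Theorem 3.1]{FJM}}]\label{FJM}
There is a universal constant $C$ such that for every disc $B\subset\R^2$ and every $\Phi\in H^1(B;\R^2)$ there exists $A\in SO(2)$ with
\[
\int_B|\nabla\Phi-A|^2\le C\int_B\dist^2(\nabla\Phi,SO(2)).
\]
\end{theorem}

The next lemma, a form of \cite[Lemma 3.2]{KP}, bounds the right-hand side by the cell energies.

\begin{lemma}\label{cell}
In stereographic coordinates, let $T$ be a triangle which meets $B_R$ and is not thin. Let $\Phi_T$ be an orientation-preserving affine map of $T$ onto an equilateral triangle of side one. Then, on $T$,
\[
|\nabla\Phi_T|\le C,\qquad \dist(\lambda\nabla\Phi_T,SO(2))\le C\big(\eps(T)+R^{-1}\big).
\]
\end{lemma}

\begin{proof}
Triangles with sides at least $\kappa$ and circumradius at most $M$ are uniformly nondegenerate. For $z\in T$, the sides of $T/\lambda(z)$ differ from the original ones by $O(1/R)$, by \eqref{stereo}. Thus $G:=(\lambda(z)\nabla\Phi_T)^{-1}$ and $G^{-1}$ are bounded. The matrix $G^TG$ is a linear function of the squares of these sides, so $|G^TG-\mathrm{Id}|\le C(\eps(T)+R^{-1})$. Since $\det G>0$, the claim follows from the polar decomposition.
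\end{proof}

\begin{proposition}[Quadratic rigidity]\label{quadratic}
Let $X\subset S_R$ be $M$-dense, let $\Gamma$ be a cap of radius $\alpha R$ with $\alpha\in(0,1]$, and let $n:=1+\#(D(X)\cap\Gamma)$. Then
\[
n\,E_2(X)\ge cR^2 .
\]
In particular, $E_2(X)\ge cR$.
\end{proposition}

\begin{proof}
The last assertion follows from the first and \eqref{fewdefects}. Set $m:=\delta R/n$, where $\delta\in(0,\alpha/10)$ will be fixed at the end. If $m<1$, then $n>\delta R$ and the claim follows from \eqref{fewdefects}. We therefore assume $m\ge1$. We use stereographic coordinates at the center of $\Gamma$ and put $U:=B_{\alpha R/3}$.

\emph{Step 1: single-valued fields.} On each triangle $T$ that is not thin, take a map $\Phi_T$ as in Lemma \ref{cell} whose image has its vertices in $\Lat$. Write
\[
a:=\partial\Phi_T,\qquad b:=\bar\partial\Phi_T .
\]
Another choice of $\Phi_T$ multiplies $a$ and $b$ by the same sixth root of unity. Hence
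\[
q:=a^6,\qquad p:=6a^5b
\]
are well defined. We set $q=p=0$ on thin triangles, where $\eps\ge\frac12$. Both functions are bounded, and Lemma \ref{cell} gives
\begin{equation}\label{modulus}
\int_U|p|^2+\big(|q|-\lambda^{-6}\big)^2\le C(E_2+1).
\end{equation}

\emph{Step 2: local rigidity.} Cover $U$ by discs $B$ of radius $m$ with bounded overlap. Let $\chi_B\in C_c^\infty(B)$ be a partition of unity on $U$ with $|\nabla\chi_B|\le C/m$. Call $B$ \emph{bad} if it meets a triangle with a vertex in $D(X)$. There are at most $Cn$ bad discs.

Let $B$ be any other disc, with center $z_B$. It is simply connected, and all vertices in it have degree six. We can therefore choose the maps $\Phi_T$ so that they fit together to a Lipschitz map $\Phi$ on $B$. Since $\lambda$ varies by at most $Cm/R$ on $B$, Theorem \ref{FJM} applied to $\lambda(z_B)\Phi$ gives $a_B\in\mathbb C$ with $|a_B|\le1$ and
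\begin{equation}\label{localFJM}
\int_B|a-a_B|^2+|b|^2\le C\int_B\Big(\eps^2+\frac{m^2}{R^2}\Big).
\end{equation}
For $\zeta\in C_c^\infty(B)$ we have $\int a\,\bar\partial\zeta=\int b\,\partial\zeta$, and so
\[
\int q\,\bar\partial\zeta-p\,\partial\zeta
=\int\big(a^6-a_B^6-6a_B^5(a-a_B)\big)\bar\partial\zeta-6\big(a^5-a_B^5\big)b\,\partial\zeta .
\]
The right-hand side has the form $\int h_B\cdot\nabla\zeta$, with $|h_B|\le C(|a-a_B|^2+|b|^2)\le C$. On a bad disc the left-hand side already has this form, with $|h_B|\le C$. By \eqref{localFJM},
\[
\sum_B\int_B|h_B|+|h_B|^2\le C\,\Xi,\qquad \Xi:=E_2+m^2n .
\]
Now take $\zeta=\chi_B\varphi$ with $\varphi\in C_c^\infty(U)$, sum over $B$, and use \eqref{modulus}. We find that, in $U$,
\begin{equation}\label{dbar}
\bar\partial q=\sigma+\Div h,\qquad \|\sigma\|_{L^1(U)}\le C\,\Xi/m,\qquad \|h\|_{L^2(U)}^2\le C\,\Xi .
\end{equation}

\emph{Step 3: conclusion.} Extend $\sigma$ and $h$ by zero, and convolve $\sigma+\Div h$ with the fundamental solution $1/(\pi z)$ of $\bar\partial$. This kernel has norm at most $CR$ in $L^1(B_R)$, and its first derivatives are bounded Fourier multipliers. By \eqref{dbar} and \eqref{modulus}, subtracting the convolution from $q$ leaves a holomorphic function $f$ on $U$ with
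\[
\int_U\big||f|-\lambda^{-6}\big|\le CR\big(\Xi/m+\Xi^{1/2}\big).
\]
The left-hand side is at least $cR^2$ for every holomorphic $f$. Otherwise, scaling and Montel's theorem would give a holomorphic function of modulus $(1+|z|^2/4)^{-6}$ on $B_{\alpha/3}$, contradicting the maximum principle. Recalling that $m=\delta R/n$, we obtain
\[
cR\le\frac{nE_2}{\delta R}+E_2^{1/2}+2\delta R,
\]
with $c$ independent of $\delta$. It remains to fix $\delta<c/4$.
\end{proof}

We turn to $E_1$. Let $k:=4\pi/\sqrt3$. For a congruent copy $\Lambda$ of $\Lat$ and a point $y_\Lambda\in\Lambda$, set
\[
\psi_\Lambda(y):=\sum_\zeta e^{i\zeta\cdot(y-y_\Lambda)} .
\]
Here $\zeta$ runs through the six shortest nonzero vectors for which the exponential equals $1$ on $\Lambda$. They have length $k$, so that $\Delta\psi_\Lambda+k^2\psi_\Lambda=0$.

The copies of $\Lat$ form a compact manifold, and $\Lambda\mapsto\psi_\Lambda|_{B_1}$ is an injective immersion. Indeed, $\psi_\Lambda$ is analytic, $\Lambda$ is its set of maximum points, and no one-parameter group of motions preserves $\Lambda$. It follows that
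\begin{equation}\label{propagate}
\|\psi_\Lambda-\psi_{\Lambda'}\|_{L^\infty(B_t(y))}\le Ct\,\|\psi_\Lambda-\psi_{\Lambda'}\|_{L^\infty(B_1(y))}\qquad\text{for }t\ge1 .
\end{equation}

\begin{lemma}[Density wave]\label{wave}
Let $X\subset S_R$ be $1$-dense and $1$-separated. There are a smooth function $\psi$ and a function $e\ge0$ on $S_R$, with $|\psi|\le C$ and $\int e\le C(E_1(X)+1)$, such that:
\begin{itemize}
\item[(i)] $|\Delta_{S_R}\psi+k^2\psi|\le Ce$;
\item[(ii)] for every $x\in S_R$ and $1\le t\le R$ there is a copy $\Lambda\subset T_xS_R$ of $\Lat$ with
\[
\fint_{B_t}|\psi\circ\exp_x-\psi_\Lambda|\le C\int_{\exp_x(B_t)}e+C\frac{t^4}{R^2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $e(x):=R^{-2}+\sum\eps(T)$, where the sum is over the triangles with a vertex within distance $30$ of $x$. For each $x$, choose a triangle whose radial projection contains $x$, and pull two of its vertices back by $\exp_x$. Let $\Lambda_x$ be the copy of $\Lat$ through the first point with an edge pointing towards the second. If $|x-x'|\le5$, then
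\begin{equation}\label{neighbors}
\|\psi_{\Lambda_{x'}}\circ\exp_{x'}^{-1}\circ\exp_x-\psi_{\Lambda_x}\|_{C^2(B_4)}\le Ce(x).
\end{equation}
This is trivial unless $e(x)$ is small. In that case, the two chosen triangles are joined by a chain of boundedly many adjacent triangles, each within $Ce(x)$ of a unit equilateral one. Consecutive triangles determine the same lattice up to an error $Ce(x)$. Moreover, $\exp_{x'}^{-1}\circ\exp_x$ is within $CR^{-2}$ of a rigid motion in $C^2$ on bounded sets. This proves \eqref{neighbors}.

We glue the functions $\psi_{\Lambda_{x'}}\circ\exp_{x'}^{-1}$ by a smooth partition of unity subordinate to unit caps centered at points $x'$, with bounded overlap and bounded derivatives. The resulting function $\psi$ satisfies
\[
\|\psi\circ\exp_x-\psi_{\Lambda_x}\|_{C^2(B_4)}\le Ce(x)\qquad\text{for every }x,
\]
which gives (i).

For (ii) we work in normal coordinates at $x$. For $y\in B_t$, the change to normal coordinates at $y$ is within $Ct^2/R^2$ of a rigid motion on $B_2(y)$. Hence there is a copy $\Lambda(y)$ with
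\[
\|\psi-\psi_{\Lambda(y)}\|_{L^\infty(B_2(y))}\le Ce'(y),\qquad e':=e+t^2/R^2 .
\]
Divide the segment between $y,y'\in B_t$ into $\lceil2t\rceil$ equal parts, with endpoints $y_i$. By \eqref{propagate},
\[
|\psi(y')-\psi_{\Lambda(y)}(y')|\le Ct\sum_ie'(y_i).
\]
If $y$ and $y'$ are independent and uniformly distributed in $B_t$, each $y_i$ has density at most $4/|B_t|$. The mean of the right-hand side is thus at most $C\int_{B_t}e'$, and a suitable choice of $y$ gives (ii).
\end{proof}

\begin{proposition}[Linear rigidity]\label{linear}
If $X\subset S_R$ is $1$-dense and $1$-separated, then $E_1(X)\ge cR^{4/3}$.
\end{proposition}

\begin{proof}
Let $\eta:=(E_1+1)R^{-4/3}$ and $t:=A\sqrt r$, where $A\ge1$ will be fixed at the end. Constants do not depend on $A$, and $o(1)$ refers to $R\to\infty$ with $A$ fixed.

Take $\psi$ and $e$ from Lemma \ref{wave}. By averaging, we can center the stereographic coordinates so that
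\[
\int_{B_{4r}}e\le C(E_1+1)\frac{r^2}{R^2}=C\eta r .
\]
Since $R^2=r^3$, Lemma \ref{wave}(i) becomes
\begin{equation}\label{helmholtz}
|\Delta\psi+k^2\psi-V\psi|\le C(e+r^{-2})\quad\text{in }B_{4r},\qquad V(y):=\frac{k^2|y|^2}{2R^2}.
\end{equation}
For $y\in B_{3r}$, the change to normal coordinates at $y$ is within $Ct/r$ of a rigid motion on $B_{3t}(y)$. Moreover, $t^4/R^2=A^4/r$. Lemma \ref{wave}(ii) therefore gives copies $\Lambda(y)$, which we choose measurably, such that
\begin{equation}\label{coherence}
\fint_{B_t(y)}|\psi-\psi_{\Lambda(y)}|^2\le\delta(y),\qquad \fint_{B_{3r}}\delta\le CA^2\eta+o(1).
\end{equation}
We may assume $\delta\ge1/t$.

\emph{Step 1: transport of the amplitudes.} Let $\rho\in C_c^\infty(B_1)$ be radial, with $\rho\ge0$, $\int\rho=1$ and $\hat\rho\ge0$, and let $\rho_t:=t^{-2}\rho(\cdot/t)$. For $y\in B_{3r}$ and $|\xi|=k$, set
\[
w(y,\xi):=\int\psi(y')e^{-i\xi\cdot y'}\rho_t(y-y')\,dy',\qquad u:=|w|^2w .
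\]
All integrals in $\xi$ are taken over the circle $|\xi|=k$.

If $\varphi\in L^2$ is supported in a disc of radius $t$, we have the trace inequality (see \cite{AH})
\begin{equation}\label{trace}
\int|\hat\varphi(\xi)|^2d\xi\le Ct\|\varphi\|_{L^2}^2 .
\end{equation}
To prove it, split the circle into four graphs over the coordinate axes, and use the Cauchy--Schwarz inequality in one variable and Plancherel's theorem in the other. In particular, $|w|\le C$ and $\int|w|^2d\xi\le C/t$.

We multiply \eqref{helmholtz} by $e^{-i\xi\cdot y}$ and convolve with $\rho_t$. We have $|\Delta w|\le Ct^{-2}$, and $V$ varies by at most $Ct/r^2\le t^{-2}$ on $B_t(y)$. Hence
\begin{equation}\label{transport}
|2i\xi\cdot\nabla w-Vw|\le g:=C(e*\rho_t+t^{-2}),\qquad r\fint_{B_{3r}}g\le C(\eta+A^{-2}).
\end{equation}
Since $V$ is real, $u$ satisfies the same pointwise inequality with $3|w|^2g$ in place of $g$. Let $I\subset B_{3r}$ be a segment from $I^-$ to $I^+$ in the direction of $\xi$, and put $S(I):=\frac1{2k}\int_IV\,ds$. Integrating along $I$ gives
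\begin{equation}\label{segment}
|u(I^+,\xi)-e^{-iS(I)}u(I^-,\xi)|\le C\int_I|w|^2g\,ds .
\end{equation}

\emph{Step 2: structure of the amplitudes.} Among the six frequencies of $\psi_{\Lambda(y)}$, let $\zeta$ be the one nearest to $\xi$. Define
\[
z(y,\xi):=e^{i\zeta\cdot(y-y_{\Lambda(y)})-i\xi\cdot y},\qquad m(y,\xi):=\hat\rho\big(t(\zeta-\xi)\big)^3\ge0 .
\]
Replacing $\psi$ by $\psi_{\Lambda(y)}$ in the definition of $w$ gives $m^{1/3}z+O(t^{-1})$. By \eqref{coherence} and \eqref{trace}, it follows that $\int|w-m^{1/3}z|^2d\xi\le C\delta/t$. The Cauchy--Schwarz inequality and $\hat\rho(0)=1$ then give
\begin{equation}\label{model}
\int|u-mz|\,d\xi\le\frac{C\sqrt{\delta(y)}}t,\qquad \int m\,d\xi\ge\frac ct .
\end{equation}
Write $\xi_j:=e^{2\pi ij/3}\xi$ for $j=0,1,2$. For almost every $\xi$, the nearest frequency rotates together with $\xi$. Since $\rho$ is radial and the three rotated copies of a vector add up to zero,
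\begin{equation}\label{triple}
m(y,\xi_j)=m(y,\xi),\qquad z(y,\xi_0)\,z(y,\xi_1)\,z(y,\xi_2)=1 .
\end{equation}

\emph{Step 3: the hexagon.} Let $h:=3^{-1/6}r$ and $v_j:=h\xi_j/k$. For $y\in B_{2r}$, consider the regular hexagon with vertices $y\pm v_j$. For each $j$, one long diagonal and two sides are parallel to $\xi_j$, and we orient them along $\xi_j$. The diagonal runs from $y-v_j$ to $y+v_j$. The sides run from $y+v_l$ to $y-v_{l'}$, where $\{j,l,l'\}=\{0,1,2\}$.

For each of these nine segments $I$, with its direction $\xi_j$, set
\begin{align*}
\omega(I)&:=e^{iS(I)}z(I^+,\xi_j)\,\overline{z(I^-,\xi_j)},\\
\mathcal E(I)&:=\big|(mz)(I^+,\xi_j)-e^{-iS(I)}(mz)(I^-,\xi_j)\big| .
\end{align*}
By \eqref{triple}, all the factors $z$ cancel in the product
\[
\prod_{\rm sides}\omega(I)\prod_{\rm diagonals}\overline{\omega(I)}
=\exp\frac i{2k}\Big(\int_{\rm sides}V\,ds-\int_{\rm diagonals}V\,ds\Big).
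\]
The sides and the diagonals both have total length $6h$ and barycenter $y$. The mean of $|\cdot-y|^2$ is $5h^2/6$ on the sides and $h^2/3$ on the diagonals. The product therefore equals
\[
\exp\Big(\frac{3ikh^3}{4R^2}\Big)=e^{i\pi}=-1,
\]
and so $\sum_I|\omega(I)-1|\ge2$.

On the other hand, $|m(I^+,\xi)-m(I^-,\xi)|\le\mathcal E(I)$, and $m(I^-,\xi)|\omega(I)-1|\le2\mathcal E(I)$. Since the nine segments connect all six vertices, we conclude that
\[
m(y+v_0,\xi)\le C\sum_I\mathcal E(I).
\]
We estimate $\mathcal E(I)$ by \eqref{segment} and by the values of $|u-mz|$ at the endpoints of $I$. We then integrate first over $y\in B_{2r}$ and afterwards over $\xi$. By \eqref{model},
\[
\frac{cr^2}t\le C\int_{B_{3r}}\int\big(|u-mz|+r|w|^2g\big)\,d\xi\,dy
\le\frac Ct\int_{B_{3r}}\big(\sqrt\delta+rg\big).
\]
In view of \eqref{coherence} and \eqref{transport}, this yields
\[
c\le A\sqrt\eta+\eta+A^{-2}+o(1).
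\]
Fixing $A$ with $A^{-2}<c/2$, we see that $\eta$ is bounded from below for large $R$.
\end{proof}

\section{Asymptotic Analysis}\label{asymptotic}

We now state the main result, and then prove the bounds from which it follows.

\begin{theorem}[Main Theorem]\label{main}
For all sufficiently large $N$, the errors in \eqref{errors} satisfy
\[
\delta^{\rm p}_N\asymp N^{-1/3},\qquad \delta^{\rm c}_N\asymp N^{-1/2},\qquad \delta^{\rm q}_N\asymp N^{-1/2},
\]
and
\[
I_N-36\pi-\frac{20\sqrt3\,\pi^2}N\asymp N^{-3/2}.
\]
Moreover, let $X\subset S_1$ be an optimal quantizer with $N$ points, or the touching set of a polyhedron realizing $I_N$. Then at most $C\sqrt N$ Voronoi cells of $X$ are not hexagons. For $\alpha\in(0,1]$ and $N\ge N_0(\alpha)$, every cap of radius $\alpha$ contains at least $c(\alpha)\sqrt N$ points of $X$ whose cell is not a hexagon.
\end{theorem}

\begin{proof}
Propositions \ref{lower}, \ref{packingupper} and \ref{coveringupper} give
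\[
N_R-N^{\rm p}(R)\asymp R^{4/3},\qquad N^{\rm c}(R)-N_R\asymp R .
\]
By \eqref{dictionary}, $1/d_N-R_N\asymp R_N^{1/3}$ and $R_N-1/(\sqrt3\rho_N)\asymp1$. These are the first two claims.

Propositions \ref{lower} and \ref{coveringupper} also show that, on $S_{R_N}$, the minima of $\Qu$ and $\Qu^*$ exceed $\frac{5\sqrt3}{72}N$ by an amount of order $R_N$. Scaling and \eqref{poly} give the next two claims. The assertions on the cells are proved in Proposition \ref{defects}.
\end{proof}

\subsection{Lower Bound}

We first regroup each of the three errors into cell energies. The following are quantitative forms of Fejes T\'oth's inequalities \cite{FT}; compare \cite{CW} for (a), and \cite{Gr1,BPT} for (c).

\begin{lemma}\label{regroup}
Let $X\subset S_R$ have $N$ points.
\begin{itemize}
\item[(a)] If $X$ is $1$-dense and $1$-separated, then $cE_1(X)\le N_R-N+C$.
\item[(b)] If $X$ is $1/\sqrt3$-dense, then $cE_2(X)\le N-N_R+C$.
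\item[(c)] If $X$ is $M$-dense and $N=N_R$, then
\[
cE_2(X)-C\le\Qu(X)-\tfrac{5\sqrt3}{72}N\le C(E_2(X)+1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The triangles have sides at least $1$ and circumradius at most $1$, so they belong to a compact family. All angles are at least $\pi/6$, and hence the largest one lies in $[\pi/3,2\pi/3]$. It follows that $|T|\ge\sqrt3/4$, with equality only for the sides $(1,1,1)$ and $(1,1,\sqrt3)$.

At $(1,1,1)$ the area has positive partial derivatives with respect to the sides. Thus $|T|-\sqrt3/4\ge c\,\eps(T)$, unless $T$ lies in a small fixed neighborhood of the obtuse equality case.

Let $T$ be such an exceptional triangle, and let $T'$ be its neighbor across the long side. Then $\eps(T')\ge\frac12$. Moreover, $T'$ is not exceptional, since otherwise its third vertex would be close to the center of the empty cap of $T$. We charge $T$ to $T'$. Each triangle is charged at most three times, so
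\[
\sum_T\big(|T|-\sqrt3/4\big)\ge cE_1 .
\]
We conclude by \eqref{hull} and $\#\Tri=2N-4$.

(b) A triangle with circumradius $\varrho\le1/\sqrt3$ and angles $\vartheta_i$ has sides $2\varrho\sin\vartheta_i$ and area $2\varrho^2\prod_i\sin\vartheta_i$. The strict concavity of $\log\sin$ gives $|T|\le\sqrt3/4-c\,\eps(T)^2$. We sum over $T$ and use \eqref{hull}.

(c) Consider an oriented edge $(x,x')$. The centers of the empty caps of its two triangles are the endpoints of the common side of the Voronoi cells of $x$ and $x'$; this side may reduce to a point. Together with $x$, they span a spherical triangle. These $6N-12$ triangles tile $S_R$.

Central projection onto the tangent plane at $x$ maps such a triangle to a planar one, with sides $p,q\le2M$ enclosing an angle $\vartheta\in[0,\pi]$ at $x$. The projection preserves $\vartheta$, and changes distances and areas by factors $1+O(R^{-2})$. The planar triangle has area $A=\frac12pq\sin\vartheta$, and its second moment about $x$ is
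\[
J=\frac A6\,(p^2+q^2+pq\cos\vartheta).
\]

Let $H(\vartheta):=\sin\vartheta/(2+\cos\vartheta)$, and let $\bar H$ be its tangent line at $\pi/3$. On $(0,\pi)$ we have
\[
H''(\vartheta)=\frac{2\sin\vartheta\,(\cos\vartheta-1)}{(2+\cos\vartheta)^3}<0,
\]
so that $\bar H-H\asymp(\vartheta-\pi/3)^2$ on $[0,\pi]$. A direct computation gives $J=W+\frac5{18}A-\frac{25}{432}\bar H$, where
\[
W:=\frac A6(p-q)^2+\frac H3\Big(\frac{pq(2+\cos\vartheta)}2-\frac5{12}\Big)^2+\frac{25}{432}(\bar H-H).
\]
The areas add up to $\frac{\sqrt3}2N+O(1)$, the angles add up to $2\pi N$, and $H(\pi/3)=\sqrt3/5$. Therefore
\[
\Qu(X)=\tfrac{5\sqrt3}{72}N+\sum W+O(1).
\]

The function $W$ is comparable to the squared distance of $(p,q,\vartheta)$ from the point $(1/\sqrt3,1/\sqrt3,\pi/3)$. Near this point, the height of the planar triangle is a smooth function of $(p,q,\vartheta)$, and it equals $\frac12|x-x'|+O(R^{-2})$. Thus $(|x-x'|-1)^2\le C(W+R^{-4})$. Conversely, $W\le C(\eps(T)^2+\eps(T')^2+R^{-4})$, where $T$ and $T'$ are the triangles containing the edge. Summing both inequalities proves (c).
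\end{proof}

To apply (c) we need the Delone property of minimizers (see \cite{Gr2}). We include the short proof.

\begin{lemma}\label{delone}
There are universal constants $M,\kappa>0$ such that, for $R=R_N$, every minimizer of $\Qu$ or $\Qu^*$ among sets of $N$ points is $M$-dense and $\kappa$-separated. In particular, the two minima differ by $O(1)$.
\end{lemma}

\begin{proof}
Both integrands $f$ satisfy $f'(t)\ge2t$ where they are finite, and $f'(t)\le4t$ for $t\le cR$. Comparison with a maximal $C$-separated set shows that the minimum is at most $CN$.

Let $X$ be a minimizer and $\varrho:=\max\dist(\cdot,X)$. An area count gives $\varrho\ge c$. Inserting a point where this maximum is attained lowers the energy of any nonempty subset of $X$ by at least $c\varrho^4$. In particular, $\varrho\le C\sqrt R$.

By Chebyshev's inequality and an area count, some point of $X$ has a cell of bounded area and bounded energy, and has another point within bounded distance. Removing it costs at most $C$, so minimality gives $\varrho\le C$. Finally, if two points are at distance $s\le1$, removing one of them costs at most $Cs$. Hence $Cs\ge c\varrho^4\ge c$.
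\end{proof}

\begin{proposition}[Lower bounds]\label{lower}
We have
\[
N^{\rm p}(R)\le N_R-cR^{4/3},\qquad N^{\rm c}(R)\ge N_R+cR .
\]
For $R=R_N$, the minima of $\Qu$ and $\Qu^*$ are at least $\frac{5\sqrt3}{72}N+cR$.
\end{proposition}

\begin{proof}
A $1$-separated set of maximal cardinality is $1$-dense. The first bound thus follows from Lemma \ref{regroup}(a) and Proposition \ref{linear}. The other bounds follow from Lemma \ref{regroup}(b) and (c), Lemma \ref{delone} and Proposition \ref{quadratic}.
\end{proof}

\subsection{Upper Bound}

We project the faces of an inscribed cube, together with their dyadic subdivisions, radially onto $S_R$. Generation $j$ consists of geodesic quadrilaterals which are uniformly bi-Lipschitz to squares of side $2^{-j}R$. We stop at the generation $J$ with $4^J\le r<4^{J+1}$, and we call its elements \emph{grains}. Their sides have length of order $r$.

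The first construction is the classical patchwork, which we recall for completeness.

\begin{proposition}\label{packingupper}
We have $N^{\rm p}(R)\ge N_R-CR^{4/3}$.
\end{proposition}

\begin{proof}
Remove from each grain the unit neighborhood of its boundary. Project the rest orthogonally onto the tangent plane at the center of the grain. The projection is $1$-Lipschitz and has Jacobian at least $1-Cr^2/R^2$. By averaging, some translate of $\Lat$ meets the image in at least $2/\sqrt3$ times its area many points. The preimages of all these points form a $1$-separated set with at least $N_R-C(R^2/r+r^2)$ elements.
\end{proof}

For coverings, the grains have to be joined more efficiently. We encode a crystal with dislocations by a map into the torus $\R^2/\Lat$. Derivatives on $S_R$ are covariant and are computed in oriented orthonormal frames. We fix $\gamma:=1/5$.

\begin{lemma}\label{coordinates}
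There are a finite family $\Sigma$ of points $p\in S_R$, possibly repeated, with weights $\ell_p\ge1$, and a smooth map $\Phi:S_R\setminus\Sigma\to\R^2/\Lat$, with the following properties.
\begin{itemize}
\item[(i)] $\sum_p\ell_p^{2\gamma}\le CR$.
\item[(ii)] If $|x-p|\ge\ell_p^\gamma$ for all $p$, then $\sum_{|x-p|\le s}\ell_p^\gamma\le Cs$ for all $s>0$.
\item[(iii)] Let $G(x):=\sum_p\ell_p^\gamma|x-p|^{-2-\gamma}$. Where $\dist(\cdot,\Sigma)\ge1$, we have $|\nabla\Phi|\le C$ and
\[
\dist^2(\nabla\Phi,SO(2))+|\det\nabla\Phi-1|+|\nabla^2\Phi|+|\nabla^3\Phi|\le CG .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the orientation of the grains.} A \emph{wall} is a common side of two grains. Its \emph{order} is the first generation $j$ whose grid contains it, and its \emph{weight} is $\ell:=4^j\le r$.

Choose oriented frames at the centers of the six quadrilaterals of generation zero. Pass them on by parallel transport along the geodesic from the center of each quadrilateral to the centers of its four children.

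Two grains separated by a wall of order $j\ge1$ have a common ancestor of generation $j-1$. The two paths from this ancestor, closed up across the wall, form a geodesic polygon of length at most $C2^{-j}R$. By the Gauss--Bonnet theorem, its holonomy is at most $C4^{-j}$. Thus the frames of the two grains differ by an angle at most $C/\ell$. For $j=0$ this bound is trivial.

For a grain $Q$, let $\Phi_Q$ be the equal-area azimuthal chart at its center, written in its frame:
\[
\Phi_Q(\exp v):=2R\sin\Big(\frac{|v|}{2R}\Big)\frac v{|v|}.
\]
Since $R^2=r^3$, within distance $Cr$ of $Q$ we have
\begin{equation}\label{lambert}
\det\nabla\Phi_Q=1,\qquad \dist(\nabla\Phi_Q,SO(2))\le\frac Cr,\qquad |\nabla^i\Phi_Q|\le C_ir^{-i}\quad(i\ge2).
\end{equation}
Near a wall of weight $\ell$ between $Q$ and $Q'$, we use the coordinate $y=\Phi_Q$ and write $\Phi_{Q'}=y+g(y)$. Then $|\nabla^ig|\le C_i\ell^{-i}$ for $i\ge1$. Both charts preserve area, so $\Div g=-\det\nabla g$.

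\emph{Step 2: zigzag walls.} Divide the wall into equal arcs of length of order $\ell$. Consider one arc, with endpoints $P,P'$, and work on the disc $B_{2|P-P'|}(P)$. The field
\[
g_0(y):=\Big(\int_{P_1}^{y_1}\Div g(s,y_2)\,ds,\ 0\Big)
\]
satisfies $|\nabla^ig_0|\le C_i\ell^{-1-i}$ for $i\ge0$, and $g-g_0$ is divergence free. After subtracting a lattice vector nearest to $g(P)$, we can write
\[
g\equiv\nabla^\perp\Psi+g_0\pmod{\Lat},\qquad |\nabla^i\Psi|\le C_i\ell^{1-i}\quad(i\ge1),
\]
where $\nabla^\perp:=(-\partial_2,\partial_1)$. For every $b\in\Lat$, the congruence also holds with $\Psi$ replaced by $\Psi_b(y):=\Psi(y)+y\times b$, where $y\times b:=y_1b_2-y_2b_1$.

Fix a small universal angle $\beta$. Let $P_0$ be the apex of an isosceles triangle with base $[P,P']$ and base angle $\beta$. We claim that there are bounded vectors $b,b'\in\Lat$ and a point $P''$ with $|P''-P_0|\le\beta|P-P'|/100$ such that
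\begin{equation}\label{noflux}
\Psi_b(P'')=\Psi_b(P),\qquad \Psi_{b'}(P'')=\Psi_{b'}(P').
\end{equation}
Let $\tau,\tau'$ be the unit vectors along $P_0-P$ and $P_0-P'$. For a large number $L$, take $b$ and $b'$ within distance one of $L\tau$ and $L\tau'$. Then \eqref{noflux} takes the form
\[
(P''-P_0)\times\tau=O(\ell/L),\qquad (P''-P_0)\times\tau'=O(\ell/L),
\]
with right-hand sides depending continuously on $P''$. Since $\tau$ and $\tau'$ are independent, Brouwer's theorem gives a solution for a suitable $L=L(\beta)$.

We replace the arc by the segments $[P,P'']$ and $[P'',P']$. The family $\Sigma$ consists of the points $P,P',P''$ of all arcs, each with the weight of its wall.

\emph{Step 3: interpolation.} Around $[P,P'']$ consider the lens
\[
\Big\{y:\ \Big|\arg\frac{y-P}{P''-y}\Big|<\frac\beta4\Big\}.
\]
Let $\chi$ be a fixed smooth function of this argument, equal to $0$ near the side facing $Q$ and to $1$ near the side facing $Q'$. In the lens we define
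\[
\Phi:=y+\nabla^\perp\big(\chi\,(\Psi_b-\Psi_b(P))\big)+\chi g_0\pmod{\Lat}.
\]
Around $[P'',P']$ we do the same with $\Psi_{b'}-\Psi_{b'}(P')$.

Both lenses lie in the rhombus with diagonal $[P,P']$ and half-angle $2\beta$. The walls meet at angles bounded from below, so for small $\beta$ all lenses are disjoint. Outside the lenses we set $\Phi:=\Phi_Q$ on each modified grain $Q$. The resulting map is smooth off $\Sigma$.

In the lens, let $d\le C\ell$ denote the distance to $\{P,P''\}$. We have $|\nabla^i\chi|\le C_id^{-i}$, and \eqref{noflux} gives $|\Psi_b-\Psi_b(P)|\le Cd$. In the coordinate $y$ it follows that
\[
|\nabla^i(\Phi-y)|\le Cd^{-i}\quad(i=1,2,3),\qquad |\Div(\Phi-y)|=|\Div(\chi g_0)|\le Cd^{-2}.
\]
By \eqref{lambert}, the left-hand side in (iii) is then at most $C(d^{-2}+r^{-2})$ in a lens, and at most $Cr^{-2}$ elsewhere. Now $d^{-2}\le CG$, because $d\le C\ell$. Also $r^{-2}\le CG$, because every grain has a wall of order $J$. This proves (iii).

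\emph{Step 4: counting.} The walls of order $j$ have total length at most $C2^jR$, so they carry at most $C2^{-j}R$ points. Since $\sum_j2^{-j}4^{2\gamma j}<\infty$, we obtain (i).

For (ii) we may assume $s\le2R$. If $4^j\le s$, the walls of order $j$ within distance $Cs$ of $x$ have total length at most $C2^js$. They carry at most $C2^{-j}s$ points, and all these orders together contribute at most $Cs\sum_j2^{-j}4^{\gamma j}\le Cs$. If $4^j>s$, at most $C$ points of order $j$ lie within distance $s$ of $x$. By hypothesis there are none unless $4^{\gamma j}\le s$. These orders contribute a geometric sum, again bounded by $Cs$.
\end{proof}

The zeros of $\Phi$ violate the covering constraint by at most $O(G)$. We remove this error by a slight compression.

\begin{proposition}\label{coveringupper}
We have $N^{\rm c}(R)\le N_R+CR$. For $R=R_N$, the minima of $\Qu$ and $\Qu^*$ are at most $\frac{5\sqrt3}{72}N+CR$.
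\end{proposition}

\begin{proof}
Let $K$ be a large number. Until $K$ is fixed, constants do not depend on it. With $Z:=K^{2/\gamma}$, set
\[
\Omega:=\{x:\ |x-p|>Z\ell_p^\gamma\text{ for all }p\in\Sigma\},\qquad
U:=K\,\nabla\sum_p\ell_p^\gamma|x-p|^{-\gamma}.
\]
A direct computation gives
\[
\Delta_{S_R}|x-p|^{-\gamma}=\gamma^2|x-p|^{-2-\gamma}+\frac{\gamma(2-\gamma)}{4R^2}|x-p|^{-\gamma}.
\]
By Lemma \ref{coordinates}(ii), we have $\sum_p\ell_p^\gamma|x-p|^{-1-\gamma}\le CZ^{-\gamma}=CK^{-2}$ on $\Omega$. Hence, on $\Omega$,
\[
\Div U\ge\gamma^2KG,\quad K^2G\le C,\quad |U|\le C,\quad |\nabla U|\le CKG,\quad |\nabla^2U|\le CG .
\]

Define $\tilde\Phi:=\Phi+\nabla\Phi\,U$ and $F:=\nabla\tilde\Phi$. Then $F=\nabla\Phi\,(\mathrm{Id}+\nabla U)+O(G)$. By Lemma \ref{coordinates}(iii),
\begin{equation}\label{corrected}
\det F=1+\Div U+O(G),\qquad \dist^2(F,SO(2))+|\nabla^2\tilde\Phi|\le CG .
\end{equation}

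Let $x\in\Omega$ be at distance at least $10$ from $\partial\Omega$. The ratio between the circumradius of a triangle and the square root of its area is smooth, and it is minimal at equilateral triangles. The lattice $F(x)^{-1}\Lat$ therefore has covering radius at most
\[
\frac{(\det F(x))^{-1/2}}{\sqrt3}+CG(x)\le\frac1{\sqrt3}-(cK-C)G(x).
\]
On the geodesic disc of radius $5$ about $x$, the function $G$ is comparable to $G(x)$. There $\tilde\Phi$ lifts to an almost isometric diffeomorphism, with
\[
\tilde\Phi(\exp_xv)=\tilde\Phi(x)+F(x)v+O(G(x)).
\]
Thus $\tilde\Phi$ has a zero within distance $1/\sqrt3-(cK-C)G(x)$ of $x$, for a larger $C$. We now fix $K$ so large that this distance is at most $1/\sqrt3$.

Let $Y$ be the set of zeros of $\tilde\Phi$ in $\Omega$ at distance at least $5$ from $\partial\Omega$. Each of them has a neighborhood which is mapped bijectively onto the open Voronoi hexagon of $\Lat$, and these neighborhoods are disjoint. By \eqref{corrected} and Lemma \ref{coordinates}(i),
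\[
\frac{\sqrt3}2\,\#Y\le\int_\Omega\det F\le4\pi R^2+C\int_\Omega G\le4\pi R^2+C\sum_p\ell_p^\gamma\le4\pi R^2+CR .
\]
The points not yet covered lie in the caps of radius $Z\ell_p^\gamma+10$ about the points $p$. Covering these caps takes at most $C\sum_p\ell_p^{2\gamma}\le CR$ further points. This proves the first claim.

Finally, let $N$ be given. By the first claim, there is a $1/\sqrt3$-dense set of exactly $N$ points on the sphere of radius $R_N-C$. By Lemma \ref{regroup}(b), it satisfies $E_2\le CR_N$. Dilation to the radius $R_N$ changes each $\eps(T)$ by $O(1/R_N)$, and so preserves this bound. We conclude by Lemma \ref{regroup}(c) and by $\Qu^*=\Qu+O(1)$.
\end{proof}

\subsection{Defects of the Minimizers}

It remains to count the cells that are not hexagons.

\begin{proposition}\label{defects}
Let $R=R_N$, and let $X\subset S_R$ minimize $\Qu$ or $\Qu^*$ among sets of $N$ points. Then at most $CR$ cells are not hexagons. Every cap $\Gamma$ of radius $\alpha R$ contains at least $cR$ points whose cell is not a hexagon.
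\end{proposition}

\begin{proof}
Lemma \ref{delone}, Lemma \ref{regroup}(c) and Proposition \ref{coveringupper} give $E_2(X)\le CR$. The first claim follows from \eqref{fewdefects}.

Let $\Gamma'$ be the cap concentric with $\Gamma$ of half the radius. For the constant $\kappa$ of Lemma \ref{delone} there are no thin triangles. By Proposition \ref{quadratic}, $\Gamma'$ therefore contains at least $cR$ vertices of degree different from six.

We still have to compare the degree $\deg x$ with the number $s(x)$ of sides of the cell of $x$. We have $3\le s(x)\le\deg x$, and the second inequality is strict when a Voronoi side degenerates. Let $\chi$ be a cutoff function supported in $\Gamma$, equal to $1$ on $\Gamma'$, and with Lipschitz constant $C/R$. Writing $\vartheta_{T,x}$ for the spherical angle of $T$ at $x$, we have
\[
\frac\pi3\sum_x\chi(x)(6-\deg x)=\sum_T\sum_{x\in T}\chi(x)\Big(\vartheta_{T,x}-\frac\pi3\Big).
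\]
The angles of a triangle add up to $\pi+O(R^{-2})$, so each triangle contributes $O(R^{-2}+\eps(T)/R)$. The total is $O(1+E_2^{1/2})=O(R^{1/2})$.

Let $n'$ be the number of points in $\Gamma$ with $s(x)\ne6$. It follows that
\[
\sum_x\chi(x)\big(\deg x-s(x)\big)=\sum_x\chi(x)\big(6-s(x)\big)+O(R^{1/2})\le3n'+CR^{1/2}.
\]
A vertex of degree different from six satisfies $s(x)\ne6$ or $\deg x>s(x)$. Hence $cR\le4n'+CR^{1/2}$, which concludes the proof.
\end{proof}

\end{document}
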